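# Kink–Antikink Resonance Windows without a Shape Mode

Claude

*Autonomous unpublished manuscript*

**Abstract.** The resonance windows of kink–antikink scattering are usually ascribed to the shape mode of the kink. Numerical work on the $\phi^6$ model and on its collective coordinate approximations has suggested that this mode is not needed. We prove, for a full field equation, that it is not. The potentials are explicit smooth deformations of the sine–Gordon potential in which no kink has a shape mode. We derive an asymptotic formula, with error bounds, whose sign decides whether the pair escapes forever after its second bounce or returns for a third. It yields two–bounce windows whose number grows without bound as the deformation is reduced. They are caused by interference between the long waves radiated in the two bounces, and the resonance frequency is the meson mass. No numerical input is used.

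## 1. Motivation

The collision of a kink with an antikink is a standard test case for soliton dynamics in non–integrable field theories. In the $\varphi^4$ model there are windows of initial velocities in which the pair bounces twice and then escapes. The usual explanation invokes the *shape mode*, a bound state in the vibration spectrum of the kink [1,2]. The first bounce excites it, and the second recovers the energy if the time $T$ between them obeys $\omega T=2\pi n+{\rm const}$.

This picture has often been tested by replacing the partial differential equation (PDE) for the field by ordinary differential equations (ODE) for collective coordinates [3]. Weigel [4] corrected an error in these ODE. He also found numerically that they produce bounces in the $\phi^6$ model, where the mode built into the ansatz does not exist. He concluded that such calculations cannot single out the shape mode as the cause, and that they support the view that it is not necessary.

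The $\varphi^4$ ODE have since been re–examined [5] and repaired [6]. Simulations of the PDE have tied windows to other discrete frequencies: modes trapped between the kinks [7], quasinormal modes [8] and modes of a sphaleron [9,10]. These results rest on numerics or formal asymptotics. The rigorous literature known to us treats pairs that stay widely separated [11], repelling kinks [12], or the critical velocity of an ODE model [13].

Here we prove that the PDE can have arbitrarily many two–bounce windows although no kink has a shape mode. The mechanism uses only the continuous spectrum. Two light kinks cross and turn into slightly heavier ones, which lack the energy to separate and cross again. Such reflections are familiar from the double sine–Gordon model [14], and radiation from a crossing is a classical subject of formal perturbation theory [15,16]. We show that the waves from the two crossings interfere, and that this small effect decides the outcome.

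Section two states the result. In section three we extend the collective coordinates to an exact change of variables. Section four computes the radiated energy and section five the time between the bounces. Section six determines the final state, and we summarize in section seven.

## 2. Kink–Antikink Model and Result

We consider
$$
\mathcal L=\tfrac12\partial_\mu\phi\,\partial^\mu\phi-U(\phi),\qquad U=1-\cos\phi+V(\phi),\qquad V=\sin\tfrac\phi2\,\big[\varepsilon B'(\phi)+\nu^2B(\phi)\big].\tag{1}
$$
Here $B\ge0$ is any smooth function with compact support in $(0,\pi)$ and $\int B\,d\phi=8$. The parameter $\nu>0$ is small, and
$$
\varepsilon=\nu^a\qquad\text{with fixed}\quad 1<a<\tfrac54 .\tag{2}
$$
The vacua are the multiples of $2\pi$, all with meson mass one. The PDE
$$
\phi_{tt}-\phi_{xx}+\sin\phi=-V'(\phi)\tag{3}
$$
is globally well posed because $U'$ is Lipschitz. The kink between $-2\pi$ and $0$ is exactly $K(x)-2\pi$, with $K(x)=4\arctan e^x$. The kink between $0$ and $2\pi$ is heavier by about $4\nu^2$.

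A light pair that comes in from infinity with velocities $\pm v$ and no radiation is given by [17]
$$
\phi=4\arctan\frac{\sinh\gamma vt}{v\cosh\gamma x}\quad(t\le0),\qquad \gamma=(1-v^2)^{-1/2}.\tag{4}
$$
This solves eq. (3) because $\phi\le0$, and its energy is $16\gamma$. We study its continuation to $t>0$. The continuation is smooth and even in $x$. By finite propagation speed it is still given by eq. (4) for $|x|\ge t+{\rm const}$.

A *bounce* is a passage of $\phi(0,t)$ from one end of $[-\pi,\pi]$ to the other. The pair *escapes* if, from some time on, $(\phi,\phi_t)$ stays within $C\nu$ of $\big(K(x-Y)-K(x+Y),0\big)$ in $H^1\times L^2$, with $Y(t)$ increasing to infinity. A *two–bounce window* is a maximal velocity interval, of positive length, with exactly two bounces followed by escape.

Constants $C$ (large) and $c_0$ (small) depend only on $B$ and $a$. **The notations $f\lesssim g$ and $f=O(g)$ allow logarithms:** both mean $|f|\le C|\ln\nu|^Cg$. The basic error size is $\delta=\varepsilon^3\nu^{-1/2}$. By eq. (2),
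$$
\nu^{5/4}\ll\varepsilon\ll\nu,\qquad \varepsilon^2\nu,\ \varepsilon\nu^2,\ \varepsilon^4\nu^{-3/2}\ll\delta,\qquad \delta+\nu^3\ll\varepsilon^2\nu^{1/2},\tag{5}
$$
where each $\ll$ holds by a positive power of $\nu$. In terms of Hankel functions we define
$$
\begin{gathered}
\Gamma=\frac\pi8\int_0^1B(4\arctan r)\,(1+r^2)\Big[2H_0^{(1)}(r)-\frac{1+r^2}{r}H_1^{(1)}(r)\Big]dr,\\
\sigma=\frac{|\Gamma|^2\varepsilon^2\sqrt\nu}{8\sqrt2\,\pi},\qquad\theta=\frac\pi4-2\arg\Gamma .
\end{gathered}\tag{6}
$$
Since $J_0(r)\ge\frac34$ and $J_1(r)/r\le\frac12$ on $(0,1]$, we have ${\rm Re}\,\Gamma>0$.

**Theorem.** *There is a constant $c_*>0$, depending only on $B$, such that the following holds with $v_*=c_*\varepsilon$ for all sufficiently small $\nu$.*

*(a) No kink of the model has a shape mode.*

*(b) For $0<v\le2v_*$ the first two bounces occur at $t=0$ and $t=T(v)$. The function $T$ is continuous, and*
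$$
T(v)=\frac{\pi}{\sqrt{\nu^2+d-v^2}}+O(\delta/\nu^3),\tag{7}
$$
*where $d=O(\varepsilon^2)$ does not depend on $v$.*

*(c) For these velocities put*
$$
D(v)=v^2-v_*^2-\sigma\cos\big(T(v)+\theta\big).\tag{8}
$$
*There is a margin $\kappa=O(\delta+\nu^3)\ll\sigma$, independent of $v$, with two properties. If $D(v)>\kappa$, the pair bounces exactly twice and escapes, and $\dot Y^2=D(v)+O(\delta+\nu^3)$ at all large times. If $D(v)<-\kappa$, it bounces a third time.*

*(d) The number of two–bounce windows is at least*
$$
(1-o(1))\frac{\sigma}{2\nu^3}=(1-o(1))\frac{|\Gamma|^2}{16\sqrt2\,\pi}\,\nu^{2a-5/2},\tag{9}
$$
*which tends to infinity as $\nu\to0$. Each window counted here contains a velocity at which $T+\theta$ is an odd multiple of $\pi$.*

We prove (a) at once. The issue is whether a mode emerges from the edge of the continuum, as in ref. [18]. Let $b=\sqrt{2U}$, with $b$ and its $\phi$–derivatives evaluated on the kink. The vibration operator factorizes as $(-\partial_x-b')(\partial_x-b')$. Apart from the zero mode it has the spectrum of the reversed product, which is $-\partial_x^2+1+W$ with $W=b'^2-bb''-1$.

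For the undeformed kinks $W=0$. For the heavy kink $b=2\sin\frac\phi2+\frac\varepsilon2B'+O(\nu^2)$. Hence $W$ is supported in a fixed interval and $|W|\le C\varepsilon$. Using $dx=d\phi/b$ and integrating by parts,
$$
\int W\,dx=\frac\varepsilon4\int B(\phi)\frac{\cos(\phi/2)}{\sin^3(\phi/2)}\,d\phi+O(\nu^2)\ge c_0\varepsilon .
$$
For $f\in H^1$ and a point $x_0$ of that interval it follows that
$$
\int(f'^2+Wf^2)\,dx\ge(1-C\varepsilon)\|f'\|_{L^2}^2-C\varepsilon|f(x_0)|\,\|f'\|_{L^2}+c_0\varepsilon f(x_0)^2\ge0 .
$$
So the zero mode is the only spectrum below the continuum.

## 3. Collective Coordinates with Radiation

**The two–soliton family.** For $s=(X,P)\ne0$ let $\beta=\sqrt{P^2+\tanh^2X}$ and $\Psi(s)=(\Phi,\Pi)$, where
$$
\begin{aligned}
\Phi&=K(\beta x+X)-K(\beta x-X)=4\arctan\frac{\sinh X}{\cosh\beta x},\\
\Pi&=2P\,[\operatorname{sech}(\beta x+X)+\operatorname{sech}(\beta x-X)].
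\end{aligned}\tag{10}
$$
We abbreviate $y=\sinh X$, $z=P\cosh X$ and $q=\operatorname{sech}X$, so that $\beta^2-1=P^2-q^2$. The flow of the vector field
$$
Z=P\,\partial_X-q^2\tanh X\,\partial_P\tag{11}
$$
conserves $\beta$ and satisfies $\dot y^2=\beta^2+(\beta^2-1)y^2$. Along this flow $\Psi$ is the sine–Gordon breather ($\beta<1$) or kink–antikink solution ($\beta\ge1$), with energy $16\beta$.

Let $\mathcal E$ be the space of real even pairs $f=(f_0,f_1)\in H^1\times L^2$. We set
$$
\Omega(f,g)=\int(f_0g_1-f_1g_0)\,dx,\qquad Af=(f_1,f_0''-f_0),\qquad A_sf=(f_1,f_0''-\cos\Phi\,f_0).
$$
The scalar product is $\langle f,g\rangle=\Omega(Af,g)$, and the free evolution $e^{tA}$ preserves its norm $\|\cdot\|$. The differential of the sine–Gordon energy at $\Psi$ is $\Omega(Z\Psi,\cdot)$. Evaluating it on $\partial_P\Psi$ gives $\Omega(\partial_X\Psi,\partial_P\Psi)=16/\beta$.

**Linear waves on this background.** Put $c=\cos(\Phi/2)$ and $\ell=\ln\Delta$, with
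$$
\Delta=\cosh^2\beta x+y^2=\cosh(\beta x+X)\cosh(\beta x-X).
$$
Let $s$ move along $Z$, and write $\Box=\partial_t^2-\partial_x^2$. If $\Box h+h=0$, then
$$
\eta=h_{tt}+(\beta^2+c)h-\ell_xh_x-\ell_th_t\tag{12}
$$
solves $\Box\eta+\cos\Phi\,\eta=0$. This formula is the linearization of the three–soliton solution [19], and it can be checked directly. From $1+c=2\cosh^2(\beta x)/\Delta$ and $1-c=2y^2/\Delta$ one finds
$$
c_t=-(1+c)\ell_t,\quad c_x=(1-c)\ell_x,\quad\Box\ell=c^2-1,\quad\Box c+2\ell_{xx}=2(1-c^2)(\beta^2+c).\tag{13}
$$
Insert eq. (12) into $\Box\eta+(2c^2-1)\eta$ and use $h_{xx}=h_{tt}+h$. The terms with $h_{xt}$ cancel. The coefficients of $h_{tt}$, $h_t$ and $h_x$ vanish by the first three identities, and that of $h$ by the last.

Equation (12) and its time derivative define a second order differential operator $\mathcal R(s):(h,h_t)\mapsto(\eta,\eta_t)$. We put $\Lambda=\beta^2-\partial_x^2$ and $R=\mathcal R\Lambda^{-1}$, and denote the $\Omega$–adjoint of $R$ by $R^\dagger$.

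**Lemma 1.** *$R(s)$ maps $\mathcal E$ onto the $\Omega$–orthogonal complement of $\partial_X\Psi$ and $\partial_P\Psi$, and*
$$
R^\dagger R=1,\qquad A_sR=RA+ZR.\tag{14}
$$
*For $\frac34\le\beta\le\frac54$ the operators $R$, $R^\dagger$ and their $s$–derivatives of fixed order have norms at most $C\langle X\rangle^C$. The same holds with any weight whose logarithm has Lipschitz constant at most $\frac12$.*

*Proof.* The coefficients of $\mathcal R$ are polynomials in $\beta$, $P$ and hyperbolic tangents and secants of $X$ and $\beta x\pm X$. The kernel of $\Lambda^{-1}$ is $e^{-\beta|x|}/2\beta$. The entry of $R$ that maps the second component to the first has order $-2$, and the other entries have order zero. This gives the bounds. The second identity in eq. (14) restates the property of eq. (12).

Next we show $\Omega(\mathcal Rh,\mathcal R\tilde h)=\Omega(\Lambda h,\Lambda\tilde h)$ and $\Omega(\mathcal Rh,\partial\Psi)=0$. For compactly supported data these expressions are analytic in $s\ne0$, so it suffices to treat $\beta<1$. By density we may then take data whose Fourier transforms are smooth with compact support away from $k=0$.

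Let $s$ follow the breather orbit, and evolve the tangent vectors by the linearized equation. All the expressions are then conserved. As $t\to\infty$, each free wave splits into two packets located at $\pm x\ge{\rm const}\cdot t$, up to errors smaller than any power of $1/t$. On these packets $\mathcal R$ tends to $(\partial_x\mp\beta)^2$, whose symbol has the modulus $k^2+\beta^2$ of $\Lambda$. This gives the first relation. The tangent vectors remain exponentially localized and grow at most linearly, which gives the second.

Finally, an element of $\ker R^\dagger$ solves the ODE system adjoint to $\mathcal R$. This is a second order $2\times2$ system with an invertible triangular leading coefficient, so its even solutions form a two–dimensional space. Hence $\ker R^\dagger$ is the tangent plane. If $f$ is $\Omega$–orthogonal to that plane, then $f-RR^\dagger f$ both lies in it and is $\Omega$–orthogonal to it, and therefore vanishes. ∎

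**Exact equations.** We now use a symplectically orthogonal decomposition, as is standard in modulation theory (see ref. [20] for two–soliton families). Let $|X|\lesssim1$ and let $\beta$ be close to one. By the implicit function theorem and Lemma 1, every state within $O(\nu)$ of such a point of the family has the locally unique form
$$
(\phi,\phi_t)=\Psi(s)+\eta,\qquad\eta=R(s)w .\tag{15}
$$
Put $m=\dot s-Z(s)$ and $\varepsilon_w=\varepsilon+\|w\|$. The PDE becomes
$$
\begin{gathered}
\dot\eta-A_s\eta=R(\dot w-Aw)+(m\cdot\partial R)w=F-m\cdot\partial\Psi,\\
F=\big(0,-V'(\Phi)-n\big)+O(\varepsilon_w^3),\qquad n=V''(\Phi)\eta_0-\tfrac12\sin\Phi\,\eta_0^2 .
\end{gathered}\tag{16}
$$
Let $\mathcal V(s)=\int V(\Phi)\,dx$. Pairing eq. (16) with the tangent vectors gives
$$
\begin{aligned}
\tfrac{16}\beta m_X&=\partial_P\mathcal V+\textstyle\int n\,\partial_P\Phi\,dx+O(\varepsilon_w|m|+\varepsilon_w^3),\\
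-\tfrac{16}\beta m_P&=\partial_X\mathcal V+\textstyle\int n\,\partial_X\Phi\,dx+O(\varepsilon_w|m|+\varepsilon_w^3).
\end{aligned}\tag{17}
$$
Thus $\dot s$ equals the Hamiltonian vector field of $H=16\beta+\mathcal V$ up to $O(\varepsilon_w^2)$.

Rescaling $x$ shows that $\mathcal V=M(X)/\beta$, where $M=0$ for $X\le0$. For large $X$, on the support of $V(\Phi)$, the profile $\Phi$ and its $X$–derivative differ from those of $K(X-\beta|x|)$ by at most $Cq^2$ at fixed $\beta$. Also $2\int V(K)\,dx=\int(\varepsilon B'+\nu^2B)\,d\phi=8\nu^2$. Hence
$$
|M-8\nu^2\mathbf 1_{X>0}|+|M'|\le C\varepsilon q^2 .\tag{18}
$$

The leading source for $w$ is $S(s)=R^\dagger(0,-V'(\Phi))$. Most of the response merely deforms the kinks, so we subtract it. Define
$$
w_d=-A^{-1}S-A^{-2}ZS,\qquad\zeta=w-w_d(s),\qquad\Sigma=A^{-2}Z^2S .\tag{19}
$$
The functions $S$, $w_d$ and $\Sigma$ vanish for $X\le c_0$. By Lemma 1 they and their $s$–derivatives are bounded by $C\langle X\rangle^C\varepsilon$, even with the weight $\exp\big(\frac12\big||x|-|X|/\beta\big|\big)$. The bounds for $\Sigma$ and $\partial_X\Sigma$ gain a factor $P^2+q^2$, and that for $\partial_P\Sigma$ gains $|P|+q$.

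Write $\|f\|_\pm=\|\langle x\rangle^{\pm3}f\|$. Applying $R^\dagger$ to eq. (16) gives
$$
\dot\zeta=A\zeta+\Sigma(s)+N_1+N_2,\qquad\|N_1\|_+\lesssim\varepsilon_w^2,\qquad\|N_2\|\lesssim\varepsilon_w(|m|+\varepsilon_w^2).\tag{20}
$$
Here $N_1=-R^\dagger(0,n)$ is localized because $V''(\Phi)$ and $\sin\Phi$ are. The term $N_2$ collects the cubic remainder and the terms containing $m$.

**Energy.** Assume $|P|+\varepsilon_w\lesssim q$ and expand the energy about $\Psi$. The linear sine–Gordon term $\Omega(Z\Psi,\eta)$ vanishes. By eq. (14) the quadratic term is $\frac12\Omega(A_s\eta,\eta)=\frac12\|w\|^2+O(q\varepsilon_w^2)$. The linear term from $V$ is $\Omega(S,w)=-\langle w_d,w\rangle+O(q\varepsilon_w^2)$. Therefore
$$
16\gamma=H(s)+\tfrac12\|\zeta\|^2-\tfrac12\|w_d(s)\|^2+O(q\varepsilon_w^2).\tag{21}
$$

**Free decay.** Let $\omega=\sqrt{1+k^2}$ and $\hat f(k)=\int(f_1-i\omega f_0)\cos kx\,dx$. Then
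$$
\langle e^{tA}f,g\rangle=\frac1{2\pi}{\rm Re}\int e^{-i\omega t}\hat f\,\overline{\hat g}\,dk,
$$
and the $W^{3,1}$ norm of $\hat f\,\overline{\hat g}$ is at most $C\|f\|_+\|g\|_+$. Apply stationary phase to the value of this product at $k=0$ times a fixed cutoff, and integrate the rest by parts once. For $t\ge1$ this gives
$$
\Big|\langle e^{tA}f,g\rangle-\frac{{\rm Re}\big[e^{-it-i\pi/4}\hat f(0)\overline{\hat g(0)}\big]}{\sqrt{2\pi t}}\Big|\le\frac Ct\|f\|_+\|g\|_+ .\tag{22}
$$
In particular, for all $t$,
$$
|\langle e^{tA}f,g\rangle|\le C\langle t\rangle^{-1/2}\|f\|_+\|g\|_+,\qquad\|e^{tA}f\|_-\le C\langle t\rangle^{-1/2}\|f\|_+ .\tag{23}
$$

## 4. Radiation from Two Bounces

We first control the solution over times of order $1/\nu$.

**Lemma 2.** *Suppose that $\|w\|\lesssim\varepsilon$, $|H-16|\lesssim\varepsilon^2$ and $|y|\le1/\nu$ at a time $t_0$. Then on $[t_0,t_0+10/\nu]$ the decomposition (15) persists, $q\ge c_0\nu$, and*
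$$
\|w\|\lesssim\varepsilon,\quad|H-16|\lesssim\varepsilon^2,\quad|P|\le Cq,\quad|m|\lesssim\varepsilon q^2+\varepsilon^2,\quad\int q\,dt\lesssim1,\tag{24}
$$
$$
\dot y=z+O(\varepsilon q+\varepsilon^2/q),\qquad\dot z=-\nu^2\max(y,0)+O(\varepsilon q+\varepsilon^2/q).\tag{25}
$$

*Proof.* Assume provisionally that $\|w\|\le\nu$, $|H-16|\le\nu^2$ and $|y|\le20/\nu$. We will improve all three bounds, so that they persist by continuity.

These bounds imply $q\ge c_0\nu$ and, by eq. (18), $|\beta^2-1|\le C(\varepsilon q^2+\nu^2)$. The identity $z^2=1+(\beta^2-1)/q^2$ then gives $|z|\le C$, which means $|P|\le Cq$. It also gives $|z|\ge\frac34$ wherever $|y|\le c_0/\nu$.

From eq. (17), $|m|\lesssim\varepsilon q^2+\nu^2$, so $\dot y=z+m_X/q=z+O(\nu)$. Thus $y$ crosses the range $|y|\le c_0/\nu$ monotonically, with speed between $\frac12$ and $C$, and only a bounded number of times. This proves $\int q\,dt\lesssim1$.

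By eq. (23),
$$
\Big\|\int e^{-tA}N_1\,dt\Big\|^2\lesssim\sup\varepsilon_w^4\iint\langle t-t'\rangle^{-1/2}dt\,dt'\lesssim\nu^{-3/2}\sup\varepsilon_w^4 .\tag{26}
$$
So the three sources in eq. (20) contribute $O(\varepsilon)$, $O(\nu^{5/4})$ and $O(\nu^2)$ to $\zeta$. Hence $\|w\|\lesssim\varepsilon$.

Returning to eq. (17), we get $|m|\lesssim\varepsilon q^2+\nu^2q+\varepsilon^2$. The middle term can be dropped, since $\nu^2q\le\varepsilon q^2+\nu^4/\varepsilon$. Because $|\partial H|\lesssim q$, we also have $|\dot H|\lesssim\varepsilon^2q$ and thus $|H-16|\lesssim\varepsilon^2$. Consequently
$$
\beta^2-1=-\tfrac18M+O(\varepsilon^2)=-\nu^2\mathbf 1_{X>0}+O(\varepsilon q^2+\varepsilon^2).
$$
This yields $|z|\le1+o(1)$ and $|y|\le12/\nu$. Equation (25) follows from $\dot y=z+m_X/q$ and $\dot z=(\beta^2-1)y+O(|m|/q)$. ∎

Our solution starts from $s=(0,\gamma)$ and $w=0$, so Lemma 2 applies with $t_0=0$. The errors in eq. (25) have time integrals $o(1)$. Gronwall's inequality in the variable $\nu t$ shows that, up to $o(1)$, the pair $(\nu y,z)$ equals $(\sin\nu t,\cos\nu t)$ until $\nu t=\pi$ and $(\pi-\nu t,-1)$ afterwards.

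Hence $y$ has exactly one further zero, which defines $T=(\pi+o(1))/\nu$. This zero is transversal, so $T$ is continuous in $v$. On $[0,T]$, $1/q$ is comparable to $1+\min(t,T-t)$.

Let $t_1<T/2$ be the first time at which $y=1/(2\nu)$. Let $t_2>T$ be the time at which $y=-1/\nu$. Since $\phi(0,t)=4\arctan y+O(\varepsilon)$, exactly two bounces occur before $t_2$.

**The emitted wave.** Put $\Xi(t)=\int_0^te^{-t'A}\Sigma(s(t'))\,dt'$. In Duhamel's formula for eq. (20), the term $N_2$ now contributes $O(\varepsilon^2)$. The contribution of $N_1$ has squared norm $O(\varepsilon^4\nu^{-3/2})$ by eq. (26). Its scalar product with $\Xi$ is
$$
\lesssim\iint\varepsilon q(t')^2\,\varepsilon^2\,\langle t'-t''\rangle^{-1/2}dt'\,dt''\lesssim\delta .
$$
Therefore
$$
\|\zeta(t)\|^2=\|\Xi(t)\|^2+O(\delta)\qquad(0\le t\le t_2).\tag{27}
$$

We compare $s(t)$ with the threshold orbit $s_0(t)=(\operatorname{arsinh}t,\langle t\rangle^{-1})$, on which $\beta=1$ and $y=t$. The integral
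$$
g=\int_0^\infty e^{-tA}\Sigma(s_0(t))\,dt=\varepsilon g_1+\nu^2g_2\tag{28}
$$
converges absolutely, because its integrand decays like $t^{-2}$ times a power of $\ln t$. The vectors $g_1$ and $g_2$ depend only on $B$.

On $[0,T/2]$, integrating eq. (25) gives $|z-1|\lesssim\varepsilon+\nu^2t^2$ and $|y-t|\lesssim\langle t\rangle(\varepsilon+\nu^2t^2)$. Hence
$$
|X-X_0|+\langle t\rangle|P-P_0|\lesssim\varepsilon+\nu^2t^2,\qquad
\|\Sigma(s)-\Sigma(s_0)\|\lesssim\varepsilon\langle t\rangle^{-2}(\varepsilon+\nu^2t^2).
$$
The last bound integrates to $O(\varepsilon\nu)$. The tail of eq. (28) beyond $t_1$ is also $O(\varepsilon\nu)$.

At the second bounce $z(T)=-1+O(\varepsilon^2)$, so the same comparison applies backwards from $T$. Let $\Theta f=(f_0,-f_1)$ be time reversal. The definitions give $\Sigma(X,-P)=-\Theta\Sigma(X,P)$ and $e^{tA}\Theta=\Theta e^{-tA}$. Since $\Sigma=0$ on $[T,t_2]$, we obtain
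$$
\Xi(t_1)=g+O(\varepsilon\nu),\qquad\Xi(t_2)=g-e^{-TA}\Theta g+O(\varepsilon\nu).\tag{29}
$$

**The interference term.** By eq. (28),
$$
\langle e^{TA}g,\Theta g\rangle=\iint\big\langle e^{(T-t-t')A}\Sigma(s_0(t)),\Theta\Sigma(s_0(t'))\big\rangle\,dt\,dt'.
$$
The region where $t$ or $t'$ exceeds $T/4$ contributes $O(\varepsilon^2\nu)$. Elsewhere we use eq. (22) with $\widehat{\Theta f}=-\overline{\hat f}$, and replace $(T-t-t')^{-1/2}$ by $T^{-1/2}$. Both steps cost $O(\varepsilon^2\nu)$. Together with eqs. (27) and (29) this gives
$$
\tfrac12\|\zeta(t_2)\|^2=\varepsilon^2\|g_1\|^2+\frac{\varepsilon^2}{\sqrt{2\pi T}}{\rm Re}\big[\hat g_1(0)^2e^{-iT-i\pi/4}\big]+O(\delta).\tag{30}
$$

It remains to compute $\hat g_1(0)$. Along $s_0$ we have $\hat\Sigma(0)=-\partial_t^2\hat S(0)$. Hence $\hat g(0)$ is the limit of $\int_0^\infty e^{i\lambda t}\hat S(0)\,dt$ as $\lambda\to1$ with ${\rm Im}\,\lambda>0$.

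For the constant pair $(1,i)$ we have $\hat S(0)=\Omega\big((1,i),S\big)$. By eq. (12) the first component of $R(1,i)$ is $c-2it/\Delta$. With $V_1=\sin\frac\phi2\,B'$ it follows that
$$
-\hat g_1(0)=\lim_{\lambda\to1}\int_0^\infty\!dt\int dx\;e^{i\lambda t}\Big(c-\frac{2it}\Delta\Big)V_1'(\Phi).
$$
Substitute $t=r\cosh x$, so that $\Phi=4\arctan r$. For ${\rm Im}\,u>0$ one has
$$
\int e^{iu\cosh x}dx=i\pi H_0^{(1)}(u),\qquad\int e^{iu\cosh x}\cosh x\,dx=-\pi H^{(1)}_1(u).
$$
These formulas and an integration by parts give
$$
-\hat g_1(0)=\frac\pi4\int\big[2rH_0^{(1)}-(1-r^2)H_1^{(1)}\big]\,dV_1=-\frac\pi4\int V_1\,\mathcal H\,\frac{dr}r,
$$
where $\mathcal H=r(1+r^2)H_0^{(1)}+(1-r^2)H_1^{(1)}$. Now $V_1\,dr/r=\frac12dB$ and
$$
\mathcal H'=(1+r^2)\big[2H_0^{(1)}-(1+r^2)H_1^{(1)}/r\big].
$$
A further integration by parts yields $\hat g_1(0)=-\Gamma$.

The function $\hat g_1$ is continuous and $\Gamma\ne0$, so $c_*=\|g_1\|/\sqrt8$ is positive.

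## 5. Time between the Bounces

The errors in eq. (25) are too large to resolve the phase in eq. (30). We remove the leading one by correcting $P$ with the momentum of the remainder, a device taken from ref. [11].

On $[0,T]$, eqs. (20) and (23) give
$$
\|\zeta(t)\|_-\lesssim\int_0^t\langle t-t'\rangle^{-1/2}\big(\varepsilon q(t')^2+\varepsilon^2\big)dt'+\varepsilon^2\lesssim\varepsilon\,q(t)^{1/2}.
$$
By the exponential weight following eq. (19), $Rw_d$ obeys the same bound on $[-1,1]$. Hence
$$
\int_{-1}^1(\eta_0^2+\eta_0'^2+\eta_1^2)\,dx\lesssim\varepsilon^2q .\tag{31}
$$

Let $\chi$ be smooth and odd, with $\chi=1$ for $x\ge1$, and put $I=\int\chi\,\eta_1\eta_0'\,dx=O(\varepsilon^2)$. Equation (16) and integration by parts give
$$
\dot I=-\frac12\int\chi'\big[\eta_1^2+\eta_0'^2-\cos\Phi\,\eta_0^2-2V'(\Phi)\eta_0\big]dx+\int\chi\,\Phi_x\,n\,dx+O(\varepsilon|m|+\varepsilon^3).
$$
The first integral is $O(\varepsilon^2q)$. This follows from eq. (31) and the fact that $\chi'V'(\Phi)=0$ unless $q\ge c_0$. In the second integral $\|n\|_{L^1}\lesssim\varepsilon^2$, and eq. (10) shows that $\chi\Phi_x=-\partial_X\Phi+O(q)$ uniformly for $X\ge0$. Thus
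$$
\dot I=-\int n\,\partial_X\Phi\,dx+O(\varepsilon^2q).
$$
For $\tilde P=P-I/16$ this cancels the corresponding term in eq. (17). Since $\varepsilon\ll q$, we are left with
$$
\dot{\tilde P}=-q^2\tanh X+O(\varepsilon q^2).\tag{32}
$$

It follows that $\frac d{dt}(\tilde P^2-q^2)=O(\varepsilon q^3)$. We integrate from $t_1$ and set $\nu_1^2=1-\beta(t_1)^2=(1+o(1))\nu^2$. Then
$$
\beta^2-1=-\nu_1^2+O(\varepsilon q^2)\qquad\text{on }[0,T].
$$
With $\tilde z=\tilde P/q$, the equations of motion improve to
$$
\dot y=\tilde z+O(\varepsilon q+\varepsilon^2/q),\qquad\dot{\tilde z}=-\nu_1^2y+O(\varepsilon q).
$$
Variation of constants gives $y=\gamma\sin(\nu_1t)/\nu_1+O(\varepsilon/\nu)$. Therefore $T=\pi/\nu_1+O(\varepsilon/\nu)$.

To find $\nu_1$ we use eq. (21) at time $t_1$. There $X=X_1=\operatorname{arsinh}(1/2\nu)$ does not depend on $v$, and $P=O(\nu)$. With eqs. (18), (27) and (29) we find
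$$
\nu_1^2=\nu^2+d-v^2+O(\delta),\qquad d=\tfrac1{16}\big(\|g\|^2-\|w_d(X_1,0)\|^2\big).
$$
Since $\varepsilon/\nu\ll\delta/\nu^3$, this proves part (b).

In particular, $T$ may be replaced by $\pi/\nu$ in the prefactor of eq. (30), at a cost $O(\delta)$. At time $t_2$ both $\mathcal V$ and $w_d$ vanish, so eqs. (21) and (30) give
$$
\beta(t_2)^2-1=D(v)+O(\delta).\tag{33}
$$

## 6. Escape and Return

The radiated energy is much larger than $\sigma$, so energy conservation alone does not settle the outcome. However, while the light kinks are apart the field stays below the support of $V$. Then $\psi=-\phi$ solves the sine–Gordon equation exactly, and its Lax pair [21] supplies a further conserved quantity. The next estimates carry no logarithms, which matters because the separation may become unbounded.

For $Y>0$ define
$$
\begin{gathered}
\rho=\|\psi-K(Y-x)\|_{H^1(0,\infty)}+\|\psi_t\|_{L^2(0,\infty)}+e^{-Y},\\
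p=\frac14\int_0^\infty\psi_t\operatorname{sech}(x-Y)\,dx .
\end{gathered}
$$

**Lemma 3.** *While $\psi$ solves the sine–Gordon equation there is a conserved number $Q$ such that, whenever $\rho$ is small,*
$$
|Q-p^2+4e^{-2Y}|\le C\rho^3 .\tag{34}
$$

*Proof.* The sine–Gordon equation is the compatibility condition of
$$
f_x=\frac14\begin{pmatrix}-2\cos\frac\psi2&-\psi_t\\ \psi_t&2\cos\frac\psi2\end{pmatrix}f,\qquad
f_t=\frac14\begin{pmatrix}0&2\sin\frac\psi2-\psi_x\\ 2\sin\frac\psi2+\psi_x&0\end{pmatrix}f .
$$
Since $\psi$ and its derivatives decay exponentially in $x$, the first system has a unique solution $f=(f_1,f_2)$ with $e^{x/2}f\to(1,0)$ as $x\to\infty$. This solution also satisfies the second system. Indeed, the difference of its two sides solves the first system and is $o(e^{-x/2})$. At $x=0$ we have $\psi_x=0$, so there
$$
\partial_t(f_1\pm f_2)=\pm\tfrac12\sin\tfrac\psi2\;(f_1\pm f_2).\tag{35}
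$$
Hence $Q=4(f_2^2-f_1^2)|_{x=0}$ is conserved.

To evaluate $Q$, put $\mu(x)=2e^{Y-x}\exp\int_x^\infty(\cos\frac\psi2-1)\,dx'$. The $L^1(0,\infty)$ norm of $\cos\frac\psi2-\tanh(x-Y)$ is at most $C\rho$. So $\mu$ equals $\operatorname{sech}(x-Y)$ with relative error at most $C\rho$. Write
$$
f_1=(e^{-Y}\mu/2)^{1/2}\alpha_1,\qquad f_2=(e^{-Y}/2\mu)^{1/2}\alpha_2 .
$$
The first system becomes
$$
\alpha_1=1+\frac14\int_x^\infty\psi_t\,\mu^{-1}\alpha_2\,dx',\qquad\alpha_2=-\frac14\int_x^\infty\psi_t\,\mu\,\alpha_1\,dx'.
$$
Iteration expresses $\alpha_2(0)$ as a sum of integrals over $0<x_1<\dots<x_{2j+1}$. Each has a factor $\psi_t/4$ at every point and the kernel
$$
\frac{\mu(x_1)\mu(x_3)\cdots\mu(x_{2j+1})}{\mu(x_2)\cdots\mu(x_{2j})}.
$$
Pair $x_{2i}$ with $x_{2i-1}$ if $x_{2i}\le Y$, and with $x_{2i+1}$ otherwise. Each pair contributes at most $Ce^{-|x-x'|}$ to the kernel, and so integrates to at most $C\rho^2$ by Young's inequality. The one unpaired point integrates to at most $C\rho$. There are $j+1$ possible pairings, so the term is bounded by $(j+1)(C\rho)^{2j+1}$.

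The series for $\mu(0)\alpha_1(0)$ has the same kernels, with $x_1=0$ fixed and no factor $\psi_t$ there. Its terms with $j\ge1$ are bounded by $(j+1)(C\rho)^{2j}$. Summing both series gives
$$
|2f_1(0)-2e^{-Y}|+|2f_2(0)+p|\le C\rho^2,\tag{36}
$$
which implies eq. (34). ∎

From $t_2$ on we fix $Y(t)$ by requiring $\psi-K(Y-x)$ to be orthogonal to $\operatorname{sech}(x-Y)$ in $L^2(0,\infty)$. Initially $Y=\ln(2/\nu)+o(1)$. We follow the solution as long as $Y\ge\ln(1/\nu)$.

The energy on the half line is $8\gamma\le8+C\varepsilon^2$. Expand it about $K(Y-x)$. The constant term differs from $8$ by at most $Ce^{-2Y}$. The linear term is a boundary term bounded by $Ce^{-Y}\rho$. The quadratic term is uniformly coercive under the orthogonality condition; a smooth partition at $x\approx Y/2$ reduces this to the spectral gap of a single kink. By continuity,
$$
\rho\le C(\varepsilon+e^{-Y})
$$
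throughout. In particular $V(\phi)$ remains zero. Differentiating the orthogonality condition gives $|\dot Y-p|\le C\rho|p|$. Lemma 3 now yields
$$
|\dot Y^2-Q-4e^{-2Y}|\le C(\varepsilon^3+e^{-3Y}).\tag{37}
$$

**Matching.** Suppose that eq. (15) also applies, with $X<0$ and $q+|P|+\|w\|\lesssim\nu$. Then $Y=|X|+O(\nu)$, and $\partial_X\Phi=2\operatorname{sech}(x-Y)+O(\nu)$ in $L^2(0,\infty)$. The condition $\Omega(\eta,\partial_X\Psi)=0$ gives $\int\eta_1\partial_X\Phi\,dx=O(\nu^2)$. Hence
$$
p=-P+O(\nu^2),\qquad Q=\beta^2-1+O(\nu^3).\tag{38}
$$
At time $t_2$ this shows that $\dot Y>0$ and, with eq. (33), that $Q=D(v)+O(\delta+\nu^3)$. We choose $\kappa$ so that $\pm D>\kappa$ implies $\pm Q>\nu^3$. Recall that $\nu^3\gg\varepsilon^3$.

**Escape.** If $Q>\nu^3$, eq. (37) gives $\dot Y^2\ge Q/2$. So $\dot Y$ never changes sign and $Y\to\infty$. The central value $\phi(0,t)$ stays near $-2\pi$, so no further bounce occurs. For large times eq. (37) gives the stated value of $\dot Y^2$.

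**Return.** Let $Q<-\nu^3$, and suppose that $Y\ge\ln(1/\nu)$ for all $t\ge t_2$. Equation (37) forces $e^{-2Y}\ge\nu^3/10$, and hence $\rho^3\ll e^{-Y}$.

At $x=0$ the two functions $f_1\pm f_2$ are bounded by eq. (36), and their product is a non–zero constant. By eq. (35), $\int_{t_2}^t\sin\frac12\psi(0,t')\,dt'$ is therefore bounded in $t$.

On the other hand, $\tilde\psi=2\pi-\psi$ solves the sine–Gordon equation with $\tilde\psi_x(0,t)=0$. Integrating that equation against $e^{-x}$ gives
$$
\tilde\psi(0,t)=\int_0^\infty(\tilde\psi-\sin\tilde\psi)e^{-x}dx-\frac d{dt}\int_0^\infty\tilde\psi_t\,e^{-x}dx .
$$
Since $|\tilde\psi-K(x-Y)|\le C\rho$, we have $\tilde\psi-\sin\tilde\psi\ge-C\rho^3$ everywhere and $\tilde\psi-\sin\tilde\psi\ge1$ for $x\ge Y$. So the first integral is at least $e^{-Y}-C\rho^3$. The second integral is bounded in time. At $x=0$ we also have $|\sin\frac\psi2-\frac12\tilde\psi|\le C\rho^3$. Thus $\int_{t_2}^t\sin\frac12\psi(0,t')\,dt'$ grows at least linearly, a contradiction.

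There is consequently a first time $t_3$ with $Y=\ln(1/\nu)$. At that time $\dot Y\le0$, and since $|Q|\lesssim\varepsilon^2$, eq. (34) gives $p=-(2+o(1))\nu$. The state is within $O(\nu)$ of $\Psi(-Y,0)$, so eqs. (15) and (38) apply again. They give
$$
\nu y=-\tfrac12+o(1),\qquad z=1+o(1),\qquad|H-16|\lesssim\varepsilon^2 .
$$
Equation (21) then gives $\|w\|^2\lesssim\varepsilon^2+\nu^3\lesssim\varepsilon^2$. These are the hypotheses of Lemma 2 with $t_0=t_3$. By eq. (25), $\nu y$ passes through zero and reaches $1-o(1)$. This is a third bounce, and part (c) is proved.

**Counting the windows.** Consider the velocities with $|v^2-v_*^2|\le\sigma-2\kappa$. By eq. (7) and $\delta\ll\sigma$, the values of $T$ at the upper and lower ends of this interval differ by $(1+o(1))\pi\sigma/\nu^3$.

For each integer $j$ such that $j\pi-\theta$ lies between these two values, let $v_j$ be the smallest velocity in the interval with $T(v_j)+\theta=j\pi$. By continuity the $v_j$ exist and increase with $j$.

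For odd $j$ we have $D(v_j)\ge2\kappa$, so a neighborhood of $v_j$ lies in a two–bounce window. For even $j$ we have $D(v_j)\le-2\kappa$, so a third bounce occurs. The windows belonging to different odd $j$ are therefore distinct. This proves part (d) and completes the proof of the theorem. ∎

## 7. Summary

We have proved for a Lorentz invariant PDE that a shape mode is not necessary for two–bounce windows. In the models of eq. (1) each bounce radiates the energy $\frac12\varepsilon^2\|g_1\|^2$ to leading order. The longest waves from the first bounce are still present when the second occurs. Their interference modulates the loss by a relative amount proportional to $T^{-1/2}\cos(T+\theta)$. Because $T$ is very sensitive to the initial velocity, this modulation opens at least of order $\nu^{2a-5/2}$ windows. For $a>\frac76$ the error in eq. (7) tends to zero, and consecutive resonant values of $v^2$ are spaced by $(4+o(1))\nu^3$.

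The result also sharpens the caution about collective coordinates expressed in ref. [4]. The only normalizable mode of these kinks is the translation. The corresponding ODE, with Hamiltonian $H(X,P)$, conserves energy and has no windows. The PDE nevertheless obeys the resonance law $\omega T=2\pi n+{\rm const}$, with $\omega$ the meson mass. A successful fit to that law therefore does not by itself show that a kink has an internal mode.

The theorem concerns the potentials of eq. (1). It does not cover the $\varphi^4$ and $\phi^6$ models themselves, which are not small deformations of the sine–Gordon model. It gives a lower bound on the number of windows, and it does not determine the fate of the pair after a third bounce. In particular, we have not proved permanent capture between the windows.
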